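\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{fact}[theo]{Fact}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{constr}[theo]{Construction}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathbb{U}}

\title{Building finitely axiomatizable uncountably categorical theories with non-trivial geometry using analysable covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{tocdepth}{1}
\maketitle

ABSTRACT. We construct a finitely axiomatizable uncountably categorical theory whose strongly minimal set is a vector space over $\Q$. To our knowledge, the existence of such a theory with non-trivial geometry had been open since Peretyat'kin's trivial example of 1980. Our theory is a 1-analysable cover of $(\Q,+)$. It refutes Hrushovski's conjecture that the division ring attached to such a theory must be finitely presented. We then prove that a division ring which is not algebraic over a finite field is attached to a finitely axiomatizable uncountably categorical theory if and only if it is computable.

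\tableofcontents

\section{Introduction}

A cover of a structure $\U$ is obtained by adjoining sorts in a way that leaves the definable sets of $\U$ unchanged. By the work of Zilber \cite{Zil93}, every uncountably categorical structure is built from a strongly minimal set by finitely many covers with finite or internal fibers. Hrushovski \cite{Hru12} described internal covers by means of definable groupoids. Haykazyan and Moosa \cite{HM18} treated 1-analysable covers with independent fibers, and Wang \cite{Wan21} allowed relations between the fibers. Wang also raised the problem of recognizing the covers that are interpretable in their base. Behind it lies a more general question: how far can the relations between fibers take a cover from its base? We show that they can make it finitely axiomatizable when the base is a vector space, and this settles an old problem.

Morley \cite{Mor65} asked whether an uncountably categorical theory can be finitely axiomatizable. A totally categorical one cannot \cite{Zil93,CHL85}, but Peretyat'kin \cite{Per80} found an example which is not $\aleph_0$-categorical; see also \cite[\S12.2]{Hod93}. Its geometry is trivial. Hrushovski \cite{Hru94} proved that the geometry of any example is locally modular. This left the question of whether it can be non-trivial, in which case it is the geometry of a vector space over a division ring. Vector spaces over an infinite division ring that is finitely presented as a ring would give an example, if such a ring exists. Hrushovski conjectured that, conversely, the division ring of any non-trivial example is infinite and finitely presented. Blossier and Bouscaren \cite{BB10} proved this for strongly minimal groups, and their introduction gives the history of the problem. We know of no earlier solution to the question or to the conjecture.

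In this paper, we answer the question positively and refute the conjecture.
\begin{itemize}
\item \textit{The theory of $(\Q,+)$ has a 1-analysable cover which is finitely axiomatizable and uncountably categorical} (Theorem \ref{theo_Q}). This cover is not almost strongly minimal, and its division ring $\Q$ is not even finitely generated as a ring.
\item \textit{A division ring which is not an algebraic extension of a finite field is the division ring of a finitely axiomatizable uncountably categorical theory if and only if it is computable} (Theorem \ref{theo_D}).
\end{itemize}

Several ingredients are not ours. The idea of excluding the cycles of a function by adding structure of higher rank is Peretyat'kin's. The description of covers by cochains goes back to Ahlbrandt and Ziegler \cite{AZ91}, and the parity argument behind Corollary \ref{no_cycles} is of the kind used in \cite{CFI92}. Coding computations into finitely many axioms is classical \cite{Kle52,Per97}. The new point is that a cover with infinite fibers can force infinitely many \textit{existence} statements about its base, such as divisibility, while being determined by that base up to isomorphism.

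First, in section 2, we recall the definitions and show that computability is necessary. Then, in section 3, we attach a cover to a definable family of maps, and determine when it exists and when it is unique. Section 4 applies this to two examples, the second of which is $(\Q,+)$. Finally, in section 5, we pass from $\Q$ to computable division rings.

\section{Covers of uncountably categorical theories}

\subsection{General definitions and context}

Languages are countable and have finitely many sorts. The cardinality of a structure is that of the union of its sorts. Theories need not be complete, but an \textit{uncountably categorical} theory is understood to be complete, with infinite models. A theory is \textit{finitely axiomatizable} if its language is finite and it is equivalent to one sentence. To obtain one-sorted examples from ours, take the disjoint union of the sorts, name each sort by a predicate, and replace functions by their graphs.

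\begin{defi}\label{defi_cover}
Let $T$ and $T'$ be theories. Assume that each sort of $T$ is a sort of $T'$, and that each symbol of $T$ is assigned a formula of $T'$ without parameters. Each model of $T'$ then yields a structure in the language of $T$, called its \textit{base}.
\begin{enumerate}
\item Suppose that $T$ and $T'$ are complete, and that the bases are models of $T$. We call $T'$ a \textit{cover} of $T$ if, in a large saturated model of $T'$, every automorphism of the base extends to the whole model. The cover is \textit{1-analysable} if each new sort has a 0-definable map to a sort of $T^{eq}$ whose fibers are internal to the base. It is \textit{finite} if these fibers can be taken finite.
\item We say that $T'$ is \textit{categorical over} $T$ if:
\begin{enumerate}
\item the bases of the models of $T'$ are exactly the models of $T$;
\item every isomorphism between the bases of two models of $T'$ extends to an isomorphism of these models;
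\item a model of $T'$ with infinite base has the cardinality of its base.
\end{enumerate}
\end{enumerate}
\end{defi}

The second notion is a form of relative categoricity. It is clearly transitive.

\begin{lemma}\label{transfer}
Let $T$ be uncountably categorical, and let $T'$ be categorical over $T$. Then $T'$ is uncountably categorical, and it is a cover of $T$. The relations on the base that are definable in $T'$, with or without parameters, are those definable in $T$.
\end{lemma}

\begin{proof}
By (a), $T'$ is consistent and has no finite model. By (c), two models of $T'$ of the same uncountable cardinality have isomorphic bases, so they are isomorphic by (b). Hence $T'$ is complete, by the \L o\'s--Vaught test. It is a cover by (b).

In a saturated model, two tuples of the base with the same type in the sense of $T$ are conjugate under an automorphism of the base. They therefore have the same type in the sense of $T'$. By compactness, $T'$ induces no new 0-definable relation. Since $T'$ is stable, a definable relation on the base is definable with parameters from the base.
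\end{proof}

\subsection{The division ring of a theory}

For a strongly minimal abelian group $G$, a \textit{quasi-endomorphism} is a definable proper subgroup of $G\times G$ whose first projection is $G$. Two quasi-endomorphisms are \textit{equivalent} if their intersection is again a quasi-endomorphism.

\begin{fact}[\cite{Hru87}; see {\cite[Chapters 4 and 5]{Pil96}}]\label{fact_ring}
Let $T$ be uncountably categorical, with non-trivial locally modular strongly minimal sets. Then $T$ interprets, with parameters, a strongly minimal abelian group $G$. Under the sum and the composition of relations, the classes of quasi-endomorphisms of $G$ form a division ring $D$. If $M$ is a model containing the parameters, then every class has a member defined over $M$, and the geometry of $G$ over $M$ is a projective geometry over $D$.
\end{fact}

Any two strongly minimal sets of $T$ are non-orthogonal, so $D$ depends only on $T$, up to isomorphism. We call it \textit{the division ring of $T$}. An uncountably categorical cover of the theory of infinite $D$-vector spaces has division ring $D$.

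A ring is \textit{computable} if it is isomorphic to a ring whose domain is a recursive set of integers and whose operations are recursive.

\begin{prop}\label{necessary}
Let $T$ be as in Fact \ref{fact_ring}. If $T$ is finitely axiomatizable, then its division ring is computable.
\end{prop}

\begin{proof}
Being complete and finitely axiomatizable, $T$ is decidable. By a theorem of Harrington \cite{Har74} and Khisamiev \cite{Khi74}, every countable model of a decidable uncountably categorical theory has a presentation with decidable elementary diagram. Take such a presentation of a countable model $M$ over which $G$ is defined.

That a given formula over $M$ defines a quasi-endomorphism is a first-order statement. So is the equivalence of two quasi-endomorphisms. Both are therefore decidable. Formulas for the sum and for the composition can be written down effectively. Choosing the first formula in each class gives a computable copy of $D$.
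\end{proof}

\section{Covers attached to definable maps}

\subsection{Constructing a cover from a family of maps}

Given a map $\nu:X\to X$, the maps $\nu\times id$ and $id\times\nu$ commute. We shall ask for lifts of these maps to a family of torsors over $X\times X$ that fail to commute above one point only.

\begin{constr}\label{constr}
Let $T$ be a theory. A \textit{datum} $\Delta$ in $T$ consists of:
\begin{itemize}
\item an integer $m\geq1$ and a 0-definable abelian group $A$;
\item non-empty 0-definable sets $P$ and $X$;
\item maps $\nu_a:X\to X$, points $o_a\in X$ and elements $\gamma_a\in A$, forming 0-definable families indexed by $a\in P$.
\end{itemize}
The maps $\nu_a$ need not be injective. Put $c_a(x,y)=\gamma_a$ if $x=y=o_a$, and $c_a(x,y)=0$ otherwise.

The theory $T[\Delta]$ has one new sort $S$, and new symbols for maps
$$\pi:S\to P\times X\times X,\qquad +:S\times A\to S,\qquad f,g:S\to S.$$
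Its axioms are those of $T$ and the following ones, where $s\in S$, $u\in A$ and $\pi(s)=(a,x,y)$.
\begin{itemize}
\item[(S1)] The map $\pi$ is onto, and $+$ is a free action of $A$ whose orbits are the fibers of $\pi$.
\item[(S2)] $\pi(f(s))=(a,\nu_a x,y)$ and $\pi(g(s))=(a,x,\nu_a y)$.
\item[(S3)] $f(s+u)=f(s)+mu$ and $g(s+u)=g(s)+mu$.
\item[(S4)] $f(g(s))=g(f(s))+c_a(x,y)$.
\end{itemize}
We also allow $A=\Z/2\Z$. In that case the action is an involution of $S$, and no sort is needed for $A$. If $T$ is finitely axiomatizable, then so is $T[\Delta]$.
\end{constr}

For the rest of this section, we fix a model $M$ of $T$, and we write $A$, $P$, $X$ for the corresponding sets in $M$. By an \textit{expansion} of $M$ we mean a model of $T[\Delta]$ with base $M$. For $a\in P$ and an arbitrary function $\xi:X^2\to A$, put
$$(d_1\xi)(x,y)=\xi(\nu_ax,y)-m\,\xi(x,y),\qquad (d_2\xi)(x,y)=\xi(x,\nu_ay)-m\,\xi(x,y).$$
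Consider the following equation, whose unknowns are arbitrary functions $\alpha,\beta:X^2\to A$:
\begin{equation*}
d_2\alpha-d_1\beta=c_a.\tag{$E_a$}
\end{equation*}

\begin{lemma}\label{coordinates}
A choice of a solution $(\alpha_a,\beta_a)$ of $(E_a)$ for each $a\in P$ defines an expansion of $M$. Every expansion is isomorphic over $M$ to one of these. The isomorphisms over $M$ from the expansion defined by $(\alpha_a,\beta_a)_a$ to the one defined by $(\alpha'_a,\beta'_a)_a$ correspond to the families $(\xi_a)_a$ such that
$$\alpha'_a=\alpha_a+d_1\xi_a\quad\text{and}\quad\beta'_a=\beta_a+d_2\xi_a.$$
\end{lemma}

\begin{proof}
Given (S1), the choice of one point in each fiber identifies $S$ with $P\times X^2\times A$. Axioms (S2) and (S3) then say that $f$ and $g$ have the form
\begin{align*}
f(a,x,y,u)&=(a,\nu_ax,y,\,mu+\alpha_a(x,y)),\\
g(a,x,y,u)&=(a,x,\nu_ay,\,mu+\beta_a(x,y)).
\end{align*}
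The last coordinates of $fg(a,x,y,u)$ and of $gf(a,x,y,u)$ are, respectively,
$$m^2u+m\beta_a(x,y)+\alpha_a(x,\nu_ay)\quad\text{and}\quad m^2u+m\alpha_a(x,y)+\beta_a(\nu_ax,y).$$
So (S4) is equivalent to the equations $(E_a)$.

A bijection that respects $\pi$ and the action of $A$ has the form $(a,x,y,u)\mapsto(a,x,y,u+\xi_a(x,y))$. It respects $f$ exactly when $\alpha_a(x,y)+\xi_a(\nu_ax,y)=m\xi_a(x,y)+\alpha'_a(x,y)$ for all $a,x,y$. The computation for $g$ is the same.
\end{proof}

\subsection{The obstruction given by a cycle}

The \textit{period} of a periodic point $x$ of a map $\nu$ is the least $n\geq1$ such that $\nu^nx=x$.

\begin{prop}\label{obstruction}
Assume that $M$ has an expansion. If $o_a$ is periodic under $\nu_a$, with period $n$, then $\gamma_a\in(m^n-1)A$. In particular, if $m=1$, then $\gamma_a=0$.
\end{prop}

\begin{proof}
Let $x_i=\nu_a^i(o_a)$. For any function $\zeta:X\to A$, we have the telescoping sum
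$$\sum_{i=0}^{n-1}m^{n-1-i}\big(\zeta(x_{i+1})-m\zeta(x_i)\big)=\zeta(x_n)-m^n\zeta(x_0)=(1-m^n)\,\zeta(o_a).$$
Let $(\alpha,\beta)$ be a solution of $(E_a)$. Evaluate $(E_a)$ at $(x_i,x_j)$, multiply by $m^{n-1-i}m^{n-1-j}$, and sum over $0\leq i,j<n$. The terms coming from $d_2\alpha$ telescope in $j$, and those coming from $d_1\beta$ telescope in $i$. So the left-hand side lies in $(m^n-1)A$. Since $x_0,\dots,x_{n-1}$ are distinct, the right-hand side is $m^{2n-2}\gamma_a$. Hence
$$\gamma_a=m^2\cdot m^{2n-2}\gamma_a-(m^n-1)(m^n+1)\gamma_a$$
lies in $(m^n-1)A$.
\end{proof}

\subsection{Comparing covers}

\begin{prop}\label{unique}
Assume that $A$ is a vector space over a field $k$ in which $m\neq0$. Assume also that $m^n\neq1$ in $k$ whenever some $\nu_a$ has a point of period $n$. Then $M$ has an expansion, and any two expansions are isomorphic over $M$.
\end{prop}

\begin{proof}
By Lemma \ref{coordinates}, we may work with one $a\in P$ at a time. Write $\nu=\nu_a$. Let $k[X]$ be the vector space with basis $X$, and let $\partial:k[X]\to k[X]$ be the linear map with $\partial[x]=[\nu x]-m[x]$.

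We claim that $\partial$ is injective. Suppose that $z=\sum_{x\in Z}z_x[x]$ lies in the kernel, where $Z$ is finite and non-empty, and no $z_x$ is zero. Then $\sum z_x[\nu x]=\sum mz_x[x]$. Since $m\neq0$, this gives $Z\subseteq\nu(Z)$. As $Z$ is finite, $\nu$ permutes $Z$. Comparing coefficients, we get $z_x=mz_{\nu x}$ for $x\in Z$. Going around a cycle of length $n$ in $Z$ gives $m^n=1$, contrary to the hypothesis.

Choose a linear map $r:k[X]\to k[X]$ with $r\partial=id$. We view the functions $X^2\to A$ as linear maps $k[X]\otimes_k k[X]\to A$, so that
$$d_1\xi=\xi\circ(\partial\otimes id),\qquad d_2\xi=\xi\circ(id\otimes\partial).$$
Put $e_1\xi=\xi\circ(r\otimes id)$ and $e_2\xi=\xi\circ(id\otimes r)$. Then
$$d_1e_1=d_2e_2=id,\qquad d_1d_2=d_2d_1,\qquad d_1e_2=e_2d_1.$$
The pair $(e_2c_a,0)$ solves $(E_a)$, which proves existence.

Now let $(\alpha,\beta)$ be the difference of two solutions, so that $d_2\alpha=d_1\beta$. Put $\beta_0=\beta-d_2e_1\alpha$. Then $d_1\beta_0=d_1\beta-d_2\alpha=0$. For $\xi=e_1\alpha+e_2\beta_0$, we get
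$$d_1\xi=\alpha+e_2d_1\beta_0=\alpha,\qquad d_2\xi=d_2e_1\alpha+\beta_0=\beta.$$
By Lemma \ref{coordinates}, this proves uniqueness.
\end{proof}

By transport of structure, uniqueness over the base gives condition (b) of Definition \ref{defi_cover}. Condition (c) always holds for $T[\Delta]$, since $|S|=|P|\cdot|X|^2\cdot|A|$.

\begin{coro}\label{no_cycles}
Let $\Delta$ be a datum in $T$ with $A=\Z/2\Z$, $m=1$ and $\gamma_a=1$ for all $a$. Assume that in every model of $T$, if some $\nu_a$ has a periodic point, then $o_b$ is periodic under $\nu_b$ for some $b\in P$. Then $T[\Delta]$ is categorical over the theory
$$T\cup\{\forall a\in P\ \forall x\in X\ \ \nu_a^n(x)\neq x\ :\ n\geq1\}.$$
\end{coro}

\begin{proof}
A model of $T$ with a periodic point has no expansion, by Proposition \ref{obstruction}. Any other model has a unique expansion, by Proposition \ref{unique} with $k=\mathbb{F}_2$.
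\end{proof}

\section{Computations}

\subsection{Example : $(\Z,x\mapsto x+1)$}

\begin{lemma}\label{successor}
Let $T$ be finitely axiomatizable, and let $t$ be a 0-definable permutation of a non-empty 0-definable set $E$. Then some finitely axiomatizable theory is categorical over the theory of those models of $T$ in which $t$ has no periodic point.
\end{lemma}

\begin{proof}
Apply Corollary \ref{no_cycles} with $P=X=E$, $\nu_a=t$ and $o_a=a$.
\end{proof}

When $T$ only says that $t$ is a permutation, this gives a finitely axiomatizable finite cover of $(\Z,x\mapsto x+1)$. It is uncountably categorical by Lemma \ref{transfer}, so we recover Peretyat'kin's theorem.

\subsection{Example : $(\Q,+)$}

Let $T_0$ say that $V$ is a non-zero abelian group with $2V=V$. Write $V^*=V\setminus\{0\}$. We define two data in $T_0$, both with $A=X=V$.
\begin{itemize}
\item The datum $\Delta_1$ has $m=1$ and $P=V^*$, with
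$$\nu_v(x)=x+v,\qquad o_v=0,\qquad\gamma_v=v.$$
\item The datum $\Delta_2$ has $m=2$ and $P=V^*\times V$, with
$$\nu_{v,w}(x)=\begin{cases}0&\text{if }x=w,\\x+v&\text{otherwise,}\end{cases}\qquad o_{v,w}=0,\qquad\gamma_{v,w}=v.$$
\end{itemize}
Let $T_\Q=T_0[\Delta_1][\Delta_2]$, and let $S_1$, $S_2$ be its two new sorts.

\begin{theo}\label{theo_Q}
The theory $T_\Q$ is finitely axiomatizable, complete and uncountably categorical. It is a 1-analysable cover of $Th(\Q,+)$. In particular, the sort $V$ is strongly minimal with non-trivial geometry, and the division ring of $T_\Q$ is $\Q$.
\end{theo}

\begin{proof}
Finite axiomatizability holds by construction. We show that $T_\Q$ is categorical over $Th(\Q,+)$, whose models are the non-zero $\Q$-vector spaces.

Let $V$ be the base of a model of $T_\Q$, and let $v\in V^*$. If $v$ had finite order, then $0$ would be periodic under $\nu_v$. Proposition \ref{obstruction}, applied to $\Delta_1$, would then give $v=0$. So $V$ is torsion-free.

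Next, let $n\geq1$ and $w=(n-1)v$. The elements $0,v,\dots,(n-1)v$ are distinct, so they form a cycle of length $n$ for $\nu_{v,w}$. Proposition \ref{obstruction}, applied to $\Delta_2$, gives $v\in(2^n-1)V$. Every odd prime $p$ divides $2^{p-1}-1$, so $v\in pV$. Since also $2V=V$, the group $V$ is divisible. It is thus a non-zero $\Q$-vector space.

Conversely, let $V$ be a non-zero $\Q$-vector space. Proposition \ref{unique} applies to both data, with $k=\Q$. For $\Delta_1$, this is because no $\nu_v$ has a periodic point. For $\Delta_2$, it is because $2^n\neq1$ for all $n\geq1$. So $V$ is the base of a model of $T_\Q$, and this model is unique up to isomorphism over $V$.

Now Lemma \ref{transfer} applies. The cover is 1-analysable because each fiber of $S_1$ or $S_2$ is a $V$-torsor.
\end{proof}

\begin{rem}
Here is division by $3$. Take $w=v$, and let $s$ be any point of $S_2$ above $(v,w,0,0)$. Both $f^2$ and $g^2$ preserve the fiber of $s$, so we can write $f^2(s)=s+u$ and $g^2(s)=s+u'$. Axiom (S3) gives $f^2g^2(s)=g^2f^2(s)+3(u'-u)$. Four applications of (S4), together with (S3), give $f^2g^2(s)=g^2f^2(s)+4v$. Hence $v=3(u'-u-v)$.
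\end{rem}

\begin{prop}
The theory $T_\Q$ is not almost strongly minimal. None of its models is interpretable in a $\Q$-vector space, even with parameters.
\end{prop}

\begin{proof}
Every strongly minimal set is non-orthogonal to $V$. So if $T_\Q$ were almost strongly minimal, a saturated model would be algebraic over $V\cup B$ for some finite set $B$. Choose $v\in V^*$ such that no element of $B\cap S_1$ lies above a triple $(v,x,y)$. For $u\in V$, consider the map which translates by $u$ in all the fibers of $S_1$ above such triples, and is the identity elsewhere. It is an automorphism fixing $V\cup B$ pointwise. So the points of these fibers are not algebraic over $V\cup B$.

A non-principal ultraproduct of the groups $\Z/p\Z$ is a non-zero $\Q$-vector space, so every sentence of $Th(\Q,+)$ has a finite model. That given formulas interpret a model of $T_\Q$, for some value of their parameters, is expressed by one sentence. If this sentence held in $(\Q,+)$, then $T_\Q$ would have a finite model.
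\end{proof}

\begin{rem}
By Lemma \ref{coordinates}, the automorphisms over $V$ act on $S_1$ as the translations by functions $\xi_v(x,y)$ that are invariant under adding $v$ to $x$ or to $y$. So the binding group of the two fibers above $(v,0,0)$ and $(v,x,0)$ is the diagonal of $V^2$ if $x\in\Z v$, and is $V^2$ otherwise. These groups are not uniformly definable. Although its language is finite, $T_\Q$ therefore belongs to the type-definable setting of \cite[\S7]{Wan21}.
\end{rem}

Infinite fibers cannot be avoided in Theorem \ref{theo_Q}.

\begin{prop}
No finite cover of $Th(\Q,+)$ is finitely axiomatizable.
\end{prop}

\begin{proof}
Let $M$ be a saturated model of a finite cover, with base $V$. We may take the language to be relational and to contain the graph of $+$. Let $\sigma$ be a sentence true in $M$, written with $\neg$, $\wedge$ and $\exists$. We may assume that $\sigma$ states that each sort is non-empty.

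For each sort $S$, fix a 0-definable relation between $S$ and some $V^l$ such that each element of $S$ is related to some tuple, and each tuple to finitely many elements. For $S=V$, take equality. If $V'$ is a subgroup of $V$, let $M(V')$ be the substructure of the elements that are related to tuples from $V'$.

Let $\exists s\,\varphi(s,\bar s)$ be a subformula of $\sigma$, and suppose that the entries of $\bar s$ are related to tuples with concatenation $\bar a$. Let $Y\subseteq V^l$ be the set of tuples related to some solution of $\varphi(s,\bar s)$. It is definable in $(V,+)$, and has finitely many conjugates over $\bar a$. In $\Q$-vector spaces all types are stationary, so $Y$ is defined by a quantifier-free formula $\psi(x,\bar a)$. By compactness, finitely many formulas $\psi$ suffice for all $\bar s$, all $\bar a$ and all subformulas of $\sigma$.

Each formula $\exists x\,\psi$ is equivalent in $V$ to a quantifier-free formula. These finitely many equivalences follow from the axioms of non-zero torsion-free abelian groups and finitely many divisibility axioms. So, for suitable $N$, they hold in a subgroup $V'\cong\Z[1/N]$ of $V$. Hence, when $\bar a$ lies in $V'$ and $Y$ is non-empty, $Y$ has a point in $V'$. The Tarski--Vaught induction on subformulas now gives $M(V')\models\sigma$. Since $V'$ is not divisible, $\sigma$ does not axiomatize $Th(M)$.
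\end{proof}

\section{Computable division rings}

In this section, we realize every computable division ring with an element of infinite multiplicative order. A first cover stores infinitely many functions in a finite language. A second one forces a program, which looks for a failure of the vector space axioms, never to halt.

\subsection{Programs}

Let $T$ be a theory with a 0-definable permutation $t$ of a non-empty 0-definable set $E$. Assume that $t$ has no periodic point in any model of $T$.

\begin{defi}
A \textit{program} in $T$ consists of the following 0-definable objects:
\begin{itemize}
\item a non-empty set $P$ of inputs, with a map $a\mapsto v_a$ from $P$ to $E$;
\item a set $C$ of configurations, and a subset $H\subseteq C$;
\item maps $\mathrm{start}:P\to C$ and $\mathrm{next}:C\setminus H\to C$.
\end{itemize}
In a model of $T$, the program \textit{halts} on $a\in P$ if $\mathrm{next}^n(\mathrm{start}(a))\in H$ for some $n\in\mathbb{N}$.
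\end{defi}

That a program halts on no input is expressed by a set of sentences, one for each $n$.

\begin{prop}\label{nonhalting}
Given a program in $T$, there is a datum $\Delta$, with $A=\Z/2\Z$, such that $T[\Delta]$ is categorical over the theory of those models of $T$ in which the program halts on no input.
\end{prop}

\begin{proof}
We add a clock to the program, and restart it whenever it halts. Let $X=C\times E$ and $o_a=(\mathrm{start}(a),v_a)$, and put
$$\nu_a(p,x)=\begin{cases}(\mathrm{next}(p),tx)&\text{if }p\notin H,\\ o_a&\text{if }p\in H.\end{cases}$$
If the program halts on $a$, then $o_a$ is periodic under $\nu_a$. Conversely, suppose that $\nu_a$ has a cycle. Since $t$ has no periodic point, the cycle contains a point $(p,x)$ with $p\in H$. It therefore contains $o_a$, and the program halts on $a$. The result follows from Corollary \ref{no_cycles}.
\end{proof}

\begin{rem}\label{charts}
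We shall describe programs by flow charts. A flow chart has finitely many registers and finitely many numbered instructions. Each register ranges over a fixed 0-definable set, and initially holds a 0-definable function of the input. An instruction either stops, or replaces the content of a register by a 0-definable function of the registers, or selects the next instruction according to a 0-definable condition on the registers.

A flow chart gives a program as follows. Keep $v_a$ in a register that is never modified. Record that the current instruction has number $l$ by placing $t^lv_a$ in another register. Let $C$ be the set of tuples of register contents in which this last register names an instruction, and let $H$ be the subset where that instruction is to stop.

A register ranging over $E$ can serve as a counter, with $t^nv_a$ standing for $n\in\mathbb{N}$. It is incremented by $t$, decremented by $t^{-1}$, and compared with zero by testing equality with $v_a$. This test is correct because $t$ has no periodic point. Every recursive function is computed by a machine with finitely many counters \cite{Min67}. So a flow chart may evaluate recursive functions of integers, coded by sign and absolute value, and may repeat a block of instructions a computed number of times.

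The set $C$ also contains configurations in which a counter stands for no integer. They are never reached from an input, and Proposition \ref{nonhalting} requires nothing of them.
\end{rem}

\subsection{Storing functions in a cover}

Let $T^t$ be the theory of non-zero abelian groups $V$ with an automorphism $t$ that has no periodic point in $V^*=V\setminus\{0\}$. Let $T^h$ be obtained from $T^t$ by adding function symbols $h_n:V\to V$, for $n\in\Z$, with the axioms $h_n(0)=0$ and no others.

\begin{constr}
By Lemma \ref{successor}, there is a finitely axiomatizable theory $T_1$ which is categorical over $T^t$. Let $T_2$ be obtained from $T_1$ by adding a sort $W$, with symbols and axioms for:
\begin{itemize}
\item a surjection $W\to(V^*)^3$, with fibers $W_{y,z,x}$, and a free action of $V$ on $W$ whose orbits are these fibers;
\item a permutation $\theta$ of $W$ which commutes with this action and maps $W_{y,z,x}$ to $W_{y,z,tx}$;
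\item two maps $i,j:(V^*)^2\to W$ with $i(y,z)\in W_{y,z,y}$ and $j(y,z)\in W_{y,z,z}$.
\end{itemize}
The theory $T_2$ is finitely axiomatizable. For $n\in\Z$ and $y\in V^*$, the points $\theta^n(i(y,t^ny))$ and $j(y,t^ny)$ lie in the same fiber. We define $h_n(y)\in V$ by
$$\theta^n(i(y,t^ny))=j(y,t^ny)+h_n(y),$$
and we put $h_n(0)=0$. Each $h_n$ is 0-definable in $T_2$.
\end{constr}

\begin{lemma}\label{memory}
With these definitions, $T_2$ is categorical over $T^h$.
\end{lemma}

\begin{proof}
Take a model of $T_2$, and fix $y,z\in V^*$. Since $t$ has no periodic point, we can choose a point above one element of each $t$-orbit in $V^*$, and propagate it by $\theta$. This gives an origin in each fiber $W_{y,z,x}$, such that $\theta$ maps origins to origins. On the orbit of $y$, we start from $i(y,z)$. If $z$ lies in another orbit, then on that orbit we start from $j(y,z)$.

These choices identify $W$ with $(V^*)^3\times V$, in such a way that
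$$\theta(y,z,x,u)=(y,z,tx,u),\qquad i(y,z)=(y,z,y,0),$$
$$j(y,z)=\begin{cases}(y,z,z,-h_n(y))&\text{if }z=t^ny,\\(y,z,z,0)&\text{if $z$ is not in the orbit of }y.\end{cases}$$
In the first case, $n$ is unique. So $W$ is determined, up to isomorphism over $V$, by $(V,+,t,(h_n)_n)$. Conversely, for any model of $T^h$, these formulas define a sort $W$ that satisfies the axioms and gives back the functions $h_n$.

No symbol relates $W$ to the extra sort of $T_1$, so isomorphisms can be lifted to the two sorts separately. Finally, $|W|=|V|$.
\end{proof}

\subsection{The characterization}

\begin{theo}\label{theo_D}
Let $D$ be a countable division ring which is not an algebraic extension of a finite field. The following are equivalent:
\begin{enumerate}
\item The ring $D$ is computable.
\item The theory of non-zero $D$-vector spaces has a cover which is finitely axiomatizable and uncountably categorical.
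\item The ring $D$ is the division ring of a finitely axiomatizable uncountably categorical theory.
\end{enumerate}
\end{theo}

\begin{proof}
The implication from 2 to 3 was noted after Fact \ref{fact_ring}, and the implication from 3 to 1 is Proposition \ref{necessary}. Assume 1.

Some $\tau\in D^\times$ has infinite order. Otherwise, $D$ would have positive characteristic, and each $d\in D$ would satisfy $d^n=d$ for some $n>1$. By Jacobson's theorem \cite{Jac45}, $D$ would be commutative, hence an algebraic extension of a finite field.

Fix a bijection $n\mapsto\lambda_n$ from $\Z$ to $D$ for which the operations defined by $\lambda_{l\oplus n}=\lambda_l+\lambda_n$ and $\lambda_{l\odot n}=\lambda_l\lambda_n$ are recursive. Let $n_1$ and $n_\tau$ be the indices of $1$ and $\tau$. Consider the following identities, for $l,n\in\Z$:
\begin{equation*}
\begin{gathered}
h_n(y+y')=h_n(y)+h_n(y'),\qquad h_{n_1}(y)=y,\qquad h_{n_\tau}(y)=ty,\\
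h_{l\oplus n}(y)=h_l(y)+h_n(y),\qquad h_{l\odot n}(y)=h_l(h_n(y)).
\end{gathered}\tag{$*$}
\end{equation*}
A model of $T^h$ satisfies them for all $y,y'$ if and only if the rule $\lambda_n\cdot y=h_n(y)$ makes it a $D$-vector space on which $t$ is multiplication by $\tau$. Every non-zero $D$-vector space arises in this way, because $\tau^n-1$ is invertible for all $n\geq1$. So we may identify $T^h\cup(*)$ with the theory of non-zero $D$-vector spaces.

We now describe a flow chart in $T_2$, with $E=V^*$. Its inputs are the triples $a=(v,y,y')\in V^*\times V\times V$, and $v_a=v$. It has one register ranging over $W$, which initially holds $i(v,v)$. Two registers ranging over $V$ hold $y$ and $y'$. The other registers range over $V$ or $V^*$, and initially hold $v$.

Suppose that an integer $n$ is stored in counters, and a vector $b$ in a register. The following subroutine computes $h_n(b)$. If $b=0$, it returns $0$. Otherwise:
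\begin{enumerate}
\item[(i)] it computes $z=t^nb$, by applying $t$ or $t^{-1}$ exactly $|n|$ times;
\item[(ii)] it places $i(b,z)$ in the register that ranges over $W$;
\item[(iii)] it applies $\theta$ or $\theta^{-1}$ to this register exactly $|n|$ times, obtaining $\theta^n(i(b,z))$;
\item[(iv)] it returns the vector by which this point differs from $j(b,z)$.
\end{enumerate}
The functions used here are 0-definable. Those which are only partially defined can be extended by any value definable from $v$, since that value is never used in a run.

The main loop runs through a recursive enumeration of the pairs $(l,n)\in\Z^2$. For each pair, it computes $l\oplus n$ and $l\odot n$, and evaluates both sides of the five identities $(*)$ at $y,y'$. It stops if one of the identities fails, and otherwise passes to the next pair. Each pass calls the subroutine a fixed number of times, so finitely many registers and instructions suffice.

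By Remark \ref{charts}, this defines a program. It halts on no input if and only if $(*)$ holds for all $l,n,y,y'$. Let $\Delta$ be given by Proposition \ref{nonhalting}, and put $T_D=T_2[\Delta]$. This theory is finitely axiomatizable, and is categorical over $T_2\cup(*)$. By Lemma \ref{memory}, the latter is categorical over $T^h\cup(*)$. So $T_D$ is categorical over the theory of non-zero $D$-vector spaces. That theory is uncountably categorical, because $D$ is countably infinite. Lemma \ref{transfer} now gives 2.
\end{proof}

\begin{coro}
A division ring of characteristic $0$ is the division ring of a finitely axiomatizable uncountably categorical theory if and only if it is computable. The fields $\Q^{alg}$, $\Q(x_1,x_2,\dots)$ and $\mathbb{F}_p(x)$, for every prime $p$, are division rings of such theories. \qed
\end{coro}

In particular, the division ring need not be finitely generated even as a division ring. The same method applies to trivial geometries.

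\begin{coro}
Let $\Gamma$ be a finitely generated group with an element of infinite order. The theory of non-empty free $\Gamma$-sets has a finitely axiomatizable, uncountably categorical finite cover if and only if $\Gamma$ has solvable word problem.
\end{coro}

\begin{proof}
Such a cover is decidable, and a word $w$ is trivial in $\Gamma$ if and only if the cover proves $\forall x\ wx=x$.

Conversely, assume that the word problem is solvable. Start with the axioms saying that the generators act as permutations of a non-empty set $E$. Let $t$ be a word of infinite order in $\Gamma$, and apply Lemma \ref{successor} to it. Consider the flow chart which, on input $v\in E$, runs through all words $w$ and computes $wv$ one letter at a time. It stops if the truth value of $wv=v$ differs from that of $w=1$ in $\Gamma$. It halts on no input exactly when the generators define a free action of $\Gamma$. Proposition \ref{nonhalting} and Lemma \ref{transfer} give the required cover. Both of its new sorts map to powers of $E$ with fibers of size at most two.
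\end{proof}

\begin{rem}
Our counters need a scalar of infinite order, so Theorem \ref{theo_D} does not treat the algebraic extensions of finite fields. We expect that none of them occurs. All our examples have Morley rank greater than $1$. They do not decide whether there is a finitely axiomatizable strongly minimal theory, nor whether there is an infinite finitely presented division ring.
\end{rem}

\begin{thebibliography}{CHL85}
\addcontentsline{toc}{section}{References}

\bibitem[AZ91]{AZ91} G. Ahlbrandt and M. Ziegler. ``What's so special about $(\Z/4\Z)^\omega$?'' \textit{Archive for Mathematical Logic} 31 (1991), 115--132.

\bibitem[BB10]{BB10} T. Blossier and E. Bouscaren. ``Finitely axiomatizable strongly minimal groups.'' \textit{Journal of Symbolic Logic} 75 (2010), 25--50.

\bibitem[CFI92]{CFI92} J.-Y. Cai, M. F\"urer and N. Immerman. ``An optimal lower bound on the number of variables for graph identification.'' \textit{Combinatorica} 12 (1992), 389--410.

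\bibitem[CHL85]{CHL85} G. Cherlin, L. Harrington and A. H. Lachlan. ``$\aleph_0$-categorical, $\aleph_0$-stable structures.'' \textit{Annals of Pure and Applied Logic} 28 (1985), 103--135.

\bibitem[Har74]{Har74} L. Harrington. ``Recursively presentable prime models.'' \textit{Journal of Symbolic Logic} 39 (1974), 305--309.

\bibitem[HM18]{HM18} L. Haykazyan and R. Moosa. ``Functoriality and uniformity in Hrushovski's groupoid-cover correspondence.'' \textit{Annals of Pure and Applied Logic} 169 (2018), 705--730.

\bibitem[Hod93]{Hod93} W. Hodges. \textit{Model Theory}. Cambridge University Press, 1993.

\bibitem[Hru87]{Hru87} E. Hrushovski. ``Locally modular regular types.'' In: \textit{Classification Theory}, Lecture Notes in Mathematics 1292, Springer, 1987, 132--164.

\bibitem[Hru94]{Hru94} E. Hrushovski. ``Finitely axiomatizable $\aleph_1$ categorical theories.'' \textit{Journal of Symbolic Logic} 59 (1994), 838--844.

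\bibitem[Hru12]{Hru12} E. Hrushovski. ``Groupoids, imaginaries and internal covers.'' \textit{Turkish Journal of Mathematics} 36 (2012), 173--198.

\bibitem[Jac45]{Jac45} N. Jacobson. ``Structure theory for algebraic algebras of bounded degree.'' \textit{Annals of Mathematics} 46 (1945), 695--707.

\bibitem[Khi74]{Khi74} N. G. Khisamiev. ``On strongly constructive models of a decidable theory.'' \textit{Izvestiya Akademii Nauk Kazakhskoi SSR, Seriya Fiziko-Matematicheskaya} (1974), no. 1, 83--84.

\bibitem[Kle52]{Kle52} S. C. Kleene. ``Finite axiomatizability of theories in the predicate calculus using additional predicate symbols.'' \textit{Memoirs of the American Mathematical Society} 10 (1952), 27--68.

\bibitem[Min67]{Min67} M. Minsky. \textit{Computation: Finite and Infinite Machines}. Prentice-Hall, 1967.

\bibitem[Mor65]{Mor65} M. Morley. ``Categoricity in power.'' \textit{Transactions of the American Mathematical Society} 114 (1965), 514--538.

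\bibitem[Per80]{Per80} M. G. Peretyat'kin. ``Example of an $\omega_1$-categorical complete finitely axiomatizable theory.'' \textit{Algebra and Logic} 19 (1980), 202--229.

\bibitem[Per97]{Per97} M. G. Peretyat'kin. \textit{Finitely Axiomatizable Theories}. Consultants Bureau, 1997.

\bibitem[Pil96]{Pil96} A. Pillay. \textit{Geometric Stability Theory}. Oxford University Press, 1996.

\bibitem[Wan21]{Wan21} P. Wang. ``Extending Hrushovski's groupoid-cover correspondence using simplicial groupoids.'' \textit{Annals of Pure and Applied Logic} 172 (2021).

\bibitem[Zil93]{Zil93} B. Zilber. \textit{Uncountably Categorical Theories}. Translations of Mathematical Monographs 117, American Mathematical Society, 1993.

\end{thebibliography}

\end{document}
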